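\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label={\rm(\roman*)},leftmargin=2.4em,itemsep=2pt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{say}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\frm}{\mathfrak m}
\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
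\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\adeg}{adeg}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\kar}{char}
\DeclareMathOperator*{\ulim}{ulim}

\title{Macaulay's bound for arbitrary projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound, in terms of degrees alone, the part of the local cohomology of a graded
ring that lifts to all nilpotent thickenings. It follows that if projective
varieties of degrees $d_1,\dots,d_k$ have no common point, then the sum of their
ideals contains every form of degree $1+\sum(d_j-1)$. We also obtain a sharp
interpolation theorem for the isolated points of an arbitrary intersection and, in
characteristic $0$, the Eisenbud--Goto inequality for Du~Bois domains of
codimension two.
\end{abstract}

\maketitle
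\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

\noindent
Degree bounds in elimination theory are usually read off from a Koszul complex, and
they become much weaker once hypersurfaces are replaced by more general varieties.

Let $K$ be an algebraically closed field, $S=K[z_0,\dots,z_r]$ and
$\frm=(z_0,\dots,z_r)$. The model statement is Macaulay's \cite{Mac16}: if $r+1$
forms of degrees $d_j$ have no common zero in $\bP^r$, then the ideal they generate
contains
\[
\frm^{\,1+\sum(d_j-1)}.
\]
The exponent is sharp and involves only the degrees. Thus one may ask whether the
same exponent works for the sum of the ideals of arbitrary varieties
$X_1,\dots,X_k\subset\bP^r$ with empty intersection.

The conjecture of Eisenbud and Goto \cite{EG84} predicted that the ideal $P$ of a
nondegenerate variety of degree $d$ and codimension $c$ satisfies
$\reg P\le d-c+1$. For two disjoint varieties this would give a positive answer,
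because regularity is subadditive in that situation \cite{Sid02,Cav07}; see
\cite{Cha07} for more general statements. However, McCullough and Peeva \cite{MP18}
showed that $\reg P$ is not bounded by any polynomial in $d$. The bounds we know of
that avoid regularity are multiplicative in the degrees or grow with $r$. Koll\'ar's
algebraic B\'ezout theorem \cite[Theorem~1.1]{Kol99} gives the exponent
$(r+1)\prod d_j$, and cutting out each $X_j$ by cones gives $(r+1)(\max d_j-1)+1$.

Our main result implies that the answer is yes, in every characteristic and with no
assumption on the singularities. The reason is that an empty intersection involves
only the following part of local cohomology, and this part is controlled by the
degree even when the regularity is not.

\begin{defn}\label{def:liftable}
Let $J\subset S$ be a homogeneous ideal. A class in $H^q_\frm(S/J)$ is
\emph{liftable} if it lies in the image of $H^q_\frm(S/J^t)\to H^q_\frm(S/J)$ for
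every $t\ge1$. The liftable classes form a graded submodule
$L^q(J)\subset H^q_\frm(S/J)$.
\end{defn}

\begin{rem}\label{rem:liftable}
All classes are liftable if $(S/J)_\frm$ has \emph{liftable local cohomology} in the
sense of Koll\'ar and Kov\'acs \cite{KK20}, or is \emph{cohomologically full} in the
sense of Dao, De~Stefani and Ma \cite{DDM21}. This is the case if $\kar K=0$ and
$S/J$ is Du~Bois, or if $\kar K>0$ and $S/J$ is $F$-pure; see
\cite[Lemma~3.3, Remark~3.4]{MSS17} and \cite[Theorem~6.1, Corollary~7.3]{KK20}.
\end{rem}

We measure an ideal $I$ by its arithmetic degree $\adeg I$, recalled in
(\ref{say:notation}). For the ideal of a variety this is just the degree.

\begin{notation}\label{not:main}
Let $I_1,\dots,I_k\subset S$ be nonzero proper homogeneous ideals. Set
\[
J:=I_1+\dots+I_k,\qquad Y:=\Proj S/J\qquad\text{and}\qquad
\delta:=\sum_{j=1}^k(\adeg I_j-1).
\]
\end{notation}

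The technical core of the paper is the following.

\begin{thm}[= Theorem~\ref{thm:main-body}]\label{thm:main}
Using Notation~\ref{not:main}, we have $L^q(J)_\ell=0$ whenever $q+\ell>\delta$.
\end{thm}

\noindent
The case $q=0$ answers the above question.

\begin{cor}\label{cor:macaulay}
If $Y=\emptyset$, then $\frm^{\delta+1}\subset J$.
\end{cor}

\noindent
The case $q=1$ applies to every intersection, proper or not.

\begin{cor}\label{cor:interpolation}
Let $Z\subset Y$ be the open and closed subscheme supported at the isolated points
of $Y$. For $\ell\ge\delta$, every section of $\cO_Z(\ell)$ is the restriction of a
form of degree $\ell$ that vanishes on the scheme $Y\setminus Z$. In particular, the
ideal sheaf of $Z$ is $(\delta+1)$-regular.
\end{cor}

Both statements are sharp, see Example~\ref{exmp:sharp}. For intersections of
hypersurfaces, the regularity of the isolated points was bounded by Chardin and
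Philippon \cite{CP99}, and for hypersurface sections of an arithmetically
Cohen--Macaulay scheme by Chardin \cite[Theorem~4.0]{Cha04}. In characteristic $0$,
the case of Corollary~\ref{cor:macaulay} with $k=2$ and $I_2$ generated by linear
forms goes back to Vasconcelos \cite{Vas96}.

Classes of topological origin are liftable, so larger values of $q$ give the next
consequence.

\begin{cor}\label{cor:topology}
Let $q\ge\max\{\delta,1\}$.
\begin{enumerate}
\item If $K=\bC$, then $\Gr^0_FH^q(Y,\bC)=0$.
\item If $\kar K=p>0$, then $H^q_{\text{\rm\'et}}(Y,\bF_p)=0$.
\end{enumerate}
\end{cor}

For a single prime of height two we can lower the bound of Theorem~\ref{thm:main}
by one, and this is the value predicted by Eisenbud and Goto.

\begin{thm}[= Theorem~\ref{thm:codim2-body}]\label{thm:codim2}
Assume that $\kar K=0$ and let $P$ be the ideal of a nondegenerate variety of
codimension two and degree $d$. Then $L^q(P)_\ell=0$ whenever $q+\ell>d-2$.
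\end{thm}

\begin{cor}\label{cor:eg}
In the situation of Theorem~\ref{thm:codim2} assume that $S/P$ is cohomologically
full, e.g., Du~Bois. Then the Eisenbud--Goto inequality $\reg P\le d-1$ holds.
\end{cor}

Some assumption on $S/P$ is needed here, since the inequality fails for certain
surfaces in $\bP^4$ \cite{HK24}. The Cohen--Macaulay case is in \cite{EG84}.
Regularity bounds for cohomologically full rings in terms of the degrees of the
defining equations are in \cite[\S4]{DDM21}.

\begin{rem}
We do not prove the Eisenbud--Goto inequality for Du~Bois domains of codimension
$c\ge3$. For these, Theorem~\ref{thm:main} gives $\reg P\le d$, which falls short by
$c-1$. Nor do we know whether, for nondegenerate varieties of codimensions $c_j$,
one can replace $d_j-1$ by $d_j-c_j$ in Corollary~\ref{cor:macaulay}.
\end{rem}

\begin{say}[{\bf Outline of the paper}]
Section~\ref{sec:examples} contains examples. In Section~\ref{sec:splitting} we show
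that, after a free graded base change, a variety of degree $d$ becomes a union of
$d$ linear spaces. This rests on a theorem of Hochster and Huneke \cite{HH92}. In
Section~\ref{sec:complexes} we multiply the Koszul complexes of these linear spaces
to get a linear complex that is exact away from the variety. In
Section~\ref{sec:vanishing} we show that such complexes control the liftable classes
and prove Theorem~\ref{thm:main}. Its corollaries are derived in
Section~\ref{sec:intersections}. Section~\ref{sec:codim2} uses the Galois group of a
general projection to prove Theorem~\ref{thm:codim2}.

The use of complexes that are exact only away from the variety is due to Gruson,
Lazarsfeld and Peskine \cite{GLP83}, who treated curves. For unions of linear spaces
over a field, the degree bounds the regularity by Derksen and Sidman \cite{DS02},
and the product of the ideals has a linear resolution by Conca and Herzog
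\cite{CH03}. Bounding the regularity of a ring by means of its thickenings appears
in \cite[\S4]{DDM21}.
\end{say}

\begin{say}[{\bf Degrees and regularity}]\label{say:notation}
Varieties are irreducible and reduced, and all rings are commutative. For a
homogeneous prime $P$ let $\deg P$ be the multiplicity of $S/P$; in particular
$\deg\frm=1$. For a proper homogeneous ideal $I$ and $P\in\Ass(S/I)$ let $m_P$ be
the length of $H^0_{P}(S_P/I_P)$. The \emph{arithmetic degree} of $I$ is
\[
\adeg I:=\sum_{P\in\Ass(S/I)}m_P\cdot\deg P .
\]
It equals the usual degree if $I$ is unmixed. We will use that
\begin{equation}\label{eq:product}
\prod_{P\in\Ass(S/I)}P^{m_P}\subset I,
\end{equation}
cf.\ \cite[\S2]{Kol99}. Indeed, let $M_i\subset S/I$ be the largest submodule of
dimension $\le i$. The associated primes of $M_i/M_{i-1}$ are the $i$-dimensional
primes $P\in\Ass(S/I)$, and its length at such a $P$ is $m_P$. Hence it is killed by
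the product of the corresponding $P^{m_P}$.

Recall that $\reg I=1+\max\{q+\ell : H^q_\frm(S/I)_\ell\ne0\}$ for a nonzero proper
homogeneous ideal $I$.
\end{say}

\section{Examples}\label{sec:examples}

\begin{exmp}[\emph{Sharpness}]\label{exmp:sharp}
Fix positive integers $d_j$ and $c_j<r$. Let $I_j$ be generated by $c_j-1$ general
linear forms and a general form of degree $d_j$. It is the ideal of a variety of
codimension $c_j$ and degree $d_j$.

If $\sum c_j=r+1$, then $S/J$ is an Artinian complete intersection with socle in
degree $\delta$, so $\frm^\delta\not\subset J$. If $\sum c_j=r$, then $Y=Z$ is a
finite complete intersection whose ideal has regularity exactly $\delta+1$.
\end{exmp}

\begin{exmp}[\emph{Embedded components}]
In $K[x,y]$ take $I_1=x\cdot(x^m,y)$ and $I_2=(y)$. Both ideals have degree $1$, but
$J=(x^{m+1},y)$. Thus embedded primes must be counted. Here $\adeg I_1=m+1$ and
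$\delta=m$, so Corollary~\ref{cor:macaulay} is again sharp.
\end{exmp}

\begin{exmp}[\emph{Varieties of large regularity}]
Let $X$ be a variety of degree $d$ with ideal $P$, and assume that $\reg P>d$, as in
\cite{MP18}. Then the classes that compute $\reg P$ are not liftable, and
Theorem~\ref{thm:main} cannot be extended to all of local cohomology. Nevertheless,
by Corollary~\ref{cor:interpolation}, every finite scheme-theoretic linear section
of $X$ is $d$-regular. This holds even for sections through points where $X$ is not
Cohen--Macaulay.
\end{exmp}

\begin{exmp}[\emph{Hodge level}]
For a variety of degree $d\ge2$, Corollary~\ref{cor:topology} applies to all
$q\ge d-1$. A smooth complex hypersurface of degree $d\geq 3$ in $\bP^{d-1}$ has
$\Gr^0_FH^{d-2}\ne0$, so this range cannot be enlarged.
\end{exmp}

\section{Splitting a variety into linear spaces}\label{sec:splitting}

\noindent
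Let $A=K[y_0,\dots,y_n]$ with $n\ge0$, and let $\Omega$ be an algebraic closure of
$K(y_1/y_0,\dots,y_n/y_0)$. We view $A$ as a graded subring of $\Omega[y_0]$, where
$\Omega$ has degree $0$. The integral closure of $A$ in $\Omega[y_0]$ is the graded
absolute integral closure $A^{+\rm gr}$. It is $\bN$-graded, and its degree $0$ part
is $K$.

\begin{thm}[{\cite[Theorem~5.15]{HH92}}]\label{thm:HH}
If $\kar K>0$, then $y_0,\dots,y_n$ is a regular sequence on $A^{+\rm gr}$.
\end{thm}

We need a substitute that works in every characteristic. The passage to
characteristic $0$ is a graded form of the ultraproduct construction of Schoutens
\cite{Sch04}.

\begin{lem}\label{lem:B}
Let $T\supset A$ be an $\bN$-graded domain that is finite over $A$. Then there exist
a field $K'\supset K$ and an $\bN$-graded $T$-algebra $B$ with $B_0=K'$ such that
\begin{enumerate}
\item\label{it:free} $B$ is a free $A\otimes_KK'$-module with a homogeneous basis
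  containing $1$,
\item\label{it:inj} $T\otimes_KK'\to B$ is injective, and
\item\label{it:aut} every graded $A$-algebra automorphism of $T$ extends to a graded
  automorphism of $B$ that is the identity on $K'$.
\end{enumerate}
\end{lem}

\begin{proof}
It is enough to find $B$ that satisfies \ref{it:aut}, in the sense of compatibility
with $T\to B$, and on which $y_0,\dots,y_n$ is a regular sequence. Indeed, set
$A'=A\otimes_KK'$. Then $\Tor_1^{A'}(B,K')=0$. Since $B$ is bounded below, the graded
Nakayama lemma shows that any homogeneous lift of a basis of $B/(y_0,\dots,y_n)B$ is
a basis of $B$. This gives \ref{it:free}. As $K$ is algebraically closed,
$T\otimes_KK'$ is a domain. It is finite over $A'$, so each of its nonzero ideals
meets $A'$ nontrivially. Thus \ref{it:inj} follows from \ref{it:free}.

Assume first that $\kar K>0$. Embed the function field of $\Proj T$ into $\Omega$.
This gives a graded embedding $T\subset A^{+\rm gr}$, and we take $K'=K$ and
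$B=A^{+\rm gr}$. Theorem~\ref{thm:HH} gives the regular sequence. An automorphism of
the function field of $\Proj T$ over that of $\Proj A$ extends to $\Omega$, and this
proves \ref{it:aut}.

Next assume that $\kar K=0$. Choose a finitely generated subring $D_0\subset K$ and
a graded $D_0[y_0,\dots,y_n]$-algebra $T_{D_0}$, finite as a module, such that
$T=T_{D_0}\otimes_{D_0}K$. Enlarging $D_0$, we may assume that the finitely many
graded $A$-automorphisms of $T$ are defined over $D_0$, and that the geometric fibers
of $T_{D_0}$ over $\Spec D_0$ are domains of dimension $n+1$.

Let $\mathcal D$ be the directed set of finitely generated subrings $D\subset K$
containing $D_0$. For each $D\in\mathcal D$ choose a homomorphism $D\to k_D$ to an
algebraically closed field of positive characteristic. Let $B_D$ be the algebra
constructed above for $T_{D_0}\otimes_{D_0}k_D$. Fix an ultrafilter on $\mathcal D$
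that contains all the sets $\{D: D\supset D'\}$ for $D'\in\mathcal D$, and take the
ultraproducts
\[
K':=\ulim_Dk_D\qquad\text{and}\qquad B:=\bigoplus_{t\ge0}\ulim_D\,(B_D)_t .
\]
Since $K=\varinjlim D$ and $T=\varinjlim T_{D_0}\otimes_{D_0}D$, we get compatible
ring homomorphisms $K\to K'=B_0$ and $T\to B$. A homogeneous relation
$y_ib=\sum_{j<i}y_jb_j$ in $B$ holds in $B_D$ for almost all $D$. Then
$b\in(y_0,\dots,y_{i-1})B_D$ for almost all $D$, with homogeneous coefficients of a
fixed degree, so $b\in(y_0,\dots,y_{i-1})B$. Hence the $y_i$ form a regular sequence
on $B$. Finally, the ultraproduct of the extensions to the $B_D$ of an automorphism
of $T$ is an extension to $B$.
\end{proof}

\begin{say}[{\bf The sheets of a projection}]\label{say:sheets}
Let $X\subset\bP^r$ be a variety of dimension $n$, codimension $c\ge1$ and degree
$d$. Let $P$ be its ideal and $R=S/P$. In general coordinates we have
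$S=A[x_1,\dots,x_c]$, the ring $R$ is finite over $A$, and the function field of $X$
is separable of degree $d$ over that of $\bP^n=\Proj A$.

The $d$ embeddings of the function field of $X$ into $\Omega$ give graded
$A$-algebra embeddings $\varphi_1,\dots,\varphi_d:R\to\Omega[y_0]$. Let $T$ be the
subring generated by their images. It is a graded domain, finite over $A$. The
Galois group $\Gamma$ of the projection $X\to\bP^n$ acts on $T$ by graded
$A$-automorphisms and permutes the $\varphi_i$. Thus $\Gamma$ is a subgroup of the
symmetric group $\mathfrak S_d$.

Let $B$ be as in Lemma~\ref{lem:B} and set
\[
\Sigma_P:=B\otimes_AS=B[x_1,\dots,x_c],\qquad s_{i\nu}:=\varphi_i(x_\nu)\in B_1,
\]
\[
\mathfrak a_i:=(x_1-s_{i1},\dots,x_c-s_{ic})\subset\Sigma_P
\qquad\text{for } i=1,\dots,d .
\]
\end{say}

\begin{prop}\label{prop:split}
With this notation, $P\Sigma_P=\mathfrak a_1\cap\dots\cap\mathfrak a_d$.
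\end{prop}

\begin{proof}
We have $\Sigma_P/P\Sigma_P=R\otimes_AB$, and $\mathfrak a_i$ is the kernel of the
map $\Sigma_P\to B$ induced by $\varphi_i$. Thus the claim is that
\[
\varphi:R\otimes_AB\longrightarrow B^{\oplus d},\qquad
f\otimes b\longmapsto\bigl(\varphi_1(f)b,\dots,\varphi_d(f)b\bigr)
\]
is injective. The finite torsion free $A$-module $R$ embeds in a free $A$-module.
Since $B$ is free over $A$, it follows that $R\otimes_AB$ is torsion free over $A$.
So it is enough to prove injectivity after tensoring with $\Frac A$. By
separability, the $\varphi_i$ induce an isomorphism
$R\otimes_A\Frac T\simeq(\Frac T)^{\oplus d}$, and $\varphi\otimes_A\Frac A$ is its
base change along $\Frac T=T\otimes_A\Frac A\to B\otimes_A\Frac A$.
\end{proof}

\section{Linear complexes}\label{sec:complexes}

\begin{defn}\label{def:complex}
An $\bN$-graded $S$-algebra $\Sigma$ is \emph{admissible} if it is a free $S$-module
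with a homogeneous basis containing $1$. It need not be noetherian.

Let $I\subset S$ be a homogeneous ideal. An \emph{$I$-complex of degree $e$ over
$\Sigma$} is a bounded complex $E=(\cdots\to E_1\to E_0)$ of graded
$\Sigma$-modules, together with a degree preserving map of complexes
$\varepsilon:E\to\Sigma$, such that
\begin{enumerate}
\item\label{it:linear} $E_a$ is a finite direct sum of copies of $\Sigma(-e-a)$,
\item\label{it:image} $\varepsilon(E_0)\subset I\Sigma$, and
\item\label{it:exact} $\varepsilon$ becomes a quasi-isomorphism after inverting any
  homogeneous $f\in I$.
\end{enumerate}
\end{defn}

Nothing is required of the homology of $E$ along the zero set of $I$. The
quasi-isomorphisms in \ref{it:exact} are maps of bounded complexes of free modules.
Hence they are homotopy equivalences, and they are preserved by tensor products and
by base change.

\begin{say}[{\bf The complex of a variety}]\label{say:EP}
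We continue with the notation of (\ref{say:sheets}). The algebra $\Sigma_P$ is
admissible by Lemma~\ref{lem:B}\ref{it:free}. Write the Koszul complex of the given
generators of $\mathfrak a_i$ as $E^{(i)}\to\Sigma_P$, where
\[
E^{(i)}_a=\textstyle\bigwedge^{a+1}\bigl(\Sigma_P(-1)^{\oplus c}\bigr)
\qquad\text{for } 0\le a\le c-1 .
\]
Set
\[
E_P:=E^{(1)}\otimes_{\Sigma_P}\dots\otimes_{\Sigma_P}E^{(d)},
\]
and let $\varepsilon:E_P\to\Sigma_P$ be the product of the $d$ augmentations.
\end{say}

\begin{prop}\label{prop:EP}
$E_P$ is a $P$-complex of degree $d$ over $\Sigma_P$.
\end{prop}

\begin{proof}
Condition \ref{it:linear} is clear. The image of $\varepsilon$ is
$\mathfrak a_1\cdots\mathfrak a_d$, which lies in $P\Sigma_P$ by
Proposition~\ref{prop:split}. Each $f\in P$ lies in every $\mathfrak a_i$, so all
the Koszul complexes become exact after inverting $f$. Then each
$E^{(i)}\to\Sigma_P$ becomes a homotopy equivalence, and so does their tensor
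product.
\end{proof}

For $P=\frm$ we take $\Sigma_\frm=S$ and let $E_\frm\to S$ be the Koszul complex of
$z_0,\dots,z_r$. This is an $\frm$-complex of degree $1=\deg\frm$.

\begin{cor}\label{cor:EI}
Let $I_1,\dots,I_k$ be nonzero proper homogeneous ideals. Then there is an
admissible algebra $\Sigma$ over which, for every $j$, there is an $I_j$-complex of
degree $\adeg I_j$.
\end{cor}

\begin{proof}
Let $\Sigma$ be the tensor product over $S$ of the algebras $\Sigma_P$, where $P$
runs through the primes associated to at least one of the $S/I_j$. The coordinates
in (\ref{say:sheets}) are chosen separately for each $P$. The algebra $\Sigma$ is
admissible, and each $E_P\otimes_{\Sigma_P}\Sigma$ is a $P$-complex of degree
$\deg P$ over $\Sigma$. For $I=I_j$ take the tensor product over $\Sigma$
\[
E=\bigotimes_{P\in\Ass(S/I)}\bigl(E_P\otimes_{\Sigma_P}\Sigma\bigr)^{\otimes m_P}.
\]
It satisfies \ref{it:linear} with $e=\adeg I$, it satisfies \ref{it:image} by
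\eqref{eq:product}, and it satisfies \ref{it:exact} since $I$ is contained in each
of its associated primes.
\end{proof}

\section{Vanishing of liftable classes}\label{sec:vanishing}

\begin{say}[{\bf The dual formulation}]\label{say:dual}
By graded local duality, the finite dimensional vector spaces $H^q_\frm(S/J)_\ell$
and $\Ext^i_S(S/J,S)_u$ are dual to each other, functorially in $S/J$, when
\[
i=r+1-q\qquad\text{and}\qquad u=-r-1-\ell .
\]
Since $H^i_J(S)=\varinjlim_t\Ext^i_S(S/J^t,S)$, the annihilator of $L^q(J)_\ell$ is
the kernel of the natural map
\begin{equation}\label{eq:natural}
\Ext^i_S(S/J,S)_u\longrightarrow H^i_J(S).
\end{equation}
Thus $L^q(J)_\ell=0$ if and only if \eqref{eq:natural} is zero. Note that
$q+\ell=-i-u$.
\end{say}

\begin{notation}\label{not:G}
Let $J$ be a proper homogeneous ideal and $\Sigma$ an admissible algebra. Let
$G=(\cdots\to G_1\to G_0)$ be a bounded complex of finite free graded
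$\Sigma$-modules such that
\begin{enumerate}
\item $G_0=\Sigma$ and the image of $G_1$ lies in $J\Sigma$, and
\item $J$ has homogeneous generators $f_1,\dots,f_m$ such that each localization
  $G_{f_a}$ is exact.
\end{enumerate}
Let $F$ be the minimal graded free resolution of $S/J$ over $S$, so that $F_0=S$.
Since $\Sigma$ is flat over $S$, the complex $F\otimes_S\Sigma$ is a resolution of
$\Sigma/J\Sigma$. By the comparison theorem, the map $G\to\Sigma/J\Sigma$ lifts to a
degree preserving chain map
\[
\psi:G\longrightarrow F\otimes_S\Sigma\qquad\text{with}\qquad\psi_0=\mathrm{id}.
\]
It is unique up to a degree preserving homotopy. We obtain maps
\[
\psi^*:\Ext^i_S(S/J,S)\longrightarrow H^i\bigl(\Hom_\Sigma(G,\Sigma)\bigr).
\]
\end{notation}

\begin{lem}\label{lem:factor}
If $\psi^*\eta=0$, then $\eta$ maps to zero in $H^i_J(S)$.
\end{lem}

\begin{proof}
Let $\check C=\bigl(S\to\bigoplus_aS_{f_a}\to\cdots\bigr)$ be the \v Cech complex
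that computes $H^\bullet_J(S)$. We have a commutative diagram of complexes
\[
\begin{CD}
\Hom_S(F,S) @<<< \Hom_S(F,\check C) @>>> \check C\\
@VVV @VVV @VVV\\
\Hom_\Sigma(G,\Sigma) @<<< \Hom_\Sigma(G,\check C\otimes_S\Sigma) @>>>
\check C\otimes_S\Sigma .
\end{CD}
\]
The arrows pointing left come from the projection $\check C\to S$, and the arrows
pointing right from the inclusions $F_0\subset F$ and $G_0\subset G$. The first two
vertical arrows are base change followed by composition with $\psi$, and the third
is base change.

The kernel of $\check C\to S$ is a bounded complex whose terms are sums of
localizations $S_f$, where $f$ is a nonempty product of the $f_a$. Both $F_f$ and
$G_f$ are bounded exact complexes of finite free modules, hence contractible.
Therefore the arrows pointing left are quasi-isomorphisms. On cohomology, the top
row gives the natural map $\Ext^i_S(S/J,S)\to H^i_J(S)$.

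It follows that if $\psi^*\eta=0$, then the image of $\eta$ in
$H^i(\check C\otimes_S\Sigma)$ is zero. But $S$ is a direct summand of the
$S$-module $\Sigma$, so $H^i(\check C)\to H^i(\check C\otimes_S\Sigma)$ is
injective.
\end{proof}

\noindent
We can now prove the main theorem.

\begin{thm}[= Theorem~\ref{thm:main}]\label{thm:main-body}
Using Notation~\ref{not:main}, we have $L^q(J)_\ell=0$ whenever $q+\ell>\delta$.
\end{thm}

\begin{proof}
Set $e_j=\adeg I_j\geq 1$. Take $\Sigma$ and an $I_j$-complex $E\to\Sigma$ of degree
$e_j$ as in Corollary~\ref{cor:EI}. Let $G^{(j)}$ be the augmented complex, so that
$G^{(j)}_0=\Sigma$ and $G^{(j)}_{a}=E_{a-1}$ for $a\ge1$. For every $a\ge0$, the
module $G^{(j)}_a$ has a basis in degrees $\le a+e_j-1$. Moreover, $G^{(j)}$ becomes
contractible after inverting any homogeneous element of $I_j$.

Set $G=G^{(1)}\otimes_\Sigma\dots\otimes_\Sigma G^{(k)}$ and choose homogeneous
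generators of $J$ from $I_1\cup\dots\cup I_k$. Then $G$ is as in
Notation~\ref{not:G}, and $G_i$ has a basis in degrees $\le i+\delta$. Since
$\Sigma$ vanishes in negative degrees,
\[
\Hom_\Sigma(G_i,\Sigma)_u=0\qquad\text{for } u<-i-\delta .
\]
By Lemma~\ref{lem:factor}, the map \eqref{eq:natural} is zero for these $u$. By
(\ref{say:dual}) this is the assertion.
\end{proof}

\section{Intersections}\label{sec:intersections}

\noindent
We use Notation~\ref{not:main} and write $Y_t:=\Proj S/J^t$. In each of the
following proofs we only need to recognize certain classes as liftable.

\begin{proof}[Proof of Corollary~\ref{cor:macaulay}]
If $Y=\emptyset$, then $H^0_\frm(S/J^t)=S/J^t$ for every $t$. Thus $L^0(J)=S/J$, and
Theorem~\ref{thm:main} says that $(S/J)_\ell=0$ for $\ell>\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:interpolation}]
There are exact sequences
\[
S_\ell\longrightarrow H^0\bigl(Y_t,\cO_{Y_t}(\ell)\bigr)
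\overset{\partial}{\longrightarrow}H^1_\frm(S/J^t)_\ell\longrightarrow0,
\]
compatible with the restrictions from $Y_t$ to $Y=Y_1$. Let $v$ be a section of
$\cO_Z(\ell)$, extended by zero to $Y$. The open and closed subscheme
$Z_t\subset Y_t$ supported on $Z$ is finite, so $v$ lifts to $Z_t$. Extending by
zero, we get a lift to $Y_t$. Hence $\partial v\in L^1(J)_\ell$. For
$\ell\ge\delta$ this group is zero by Theorem~\ref{thm:main}, so $v$ comes from
$S_\ell$.

In particular $H^1(\bP^r,\mathcal I_Z(\delta))=0$. For $i\ge2$ we have
$H^i(\bP^r,\mathcal I_Z(\delta+1-i))=H^i(\bP^r,\cO(\delta+1-i))=0$, since $Z$ is
finite and $\delta\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:topology}]
For $q\ge1$ we have $H^q(Y_t,\cO_{Y_t})=H^{q+1}_\frm(S/J^t)_0$. Let $\Lambda$ be the
constant sheaf $\bC$ in the analytic topology in the first case, and the constant
sheaf $\bF_p$ in the \'etale topology in the second. Neither topology changes when
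$Y$ is replaced by $Y_t$, and $\Lambda\to\cO_Y$ factors through $\cO_{Y_t}$. Using
GAGA in the first case, we see that the image of
\[
\alpha:H^q(Y,\Lambda)\longrightarrow H^q(Y,\cO_Y)
\]
lies in $L^{q+1}(J)_0$. So $\alpha=0$ for $q\ge\max\{\delta,1\}$ by
Theorem~\ref{thm:main}.

If $K=\bC$, then the surjection $H^q(Y,\bC)\to\Gr^0_FH^q(Y,\bC)$ factors through
$\alpha$ by \cite{DB81}. If $\kar K=p$, then $\alpha$ is injective by the
Artin--Schreier sequence, because Frobenius minus the identity is surjective on the
finite dimensional $K$-vector space $H^{q-1}(Y,\cO_Y)$.
\end{proof}

\section{Codimension two}\label{sec:codim2}

\noindent
In this section $\kar K=0$ and $X\subset\bP^r$ is a nondegenerate variety of
codimension $c=2$ and degree $d$. In particular $n=\dim X\ge1$ and $d\ge3$. We use
the notation of (\ref{say:sheets}) and (\ref{say:EP}), and write $\Sigma=\Sigma_P$
and $E=E_P$. Note that $\Sigma_0=K'$.

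\begin{say}[{\bf The Galois group}]\label{say:galois}
In general coordinates we have $\Gamma=\mathfrak S_d$. To see this, note that the
center of the projection is a general line, and that a general line in $\bP^n$
corresponds to a general $\bP^3$ containing the center. Then $C=X\cap\bP^3$ is a
nondegenerate integral curve, and $C\to\bP^1$ is given by a general pencil of
planes. The monodromy group of the plane sections of $C$ over the dual projective
space is $\mathfrak S_d$ \cite[Chapter~III, \S1]{ACGH85}. By Bertini's theorem,
applied to the Galois closure, the group stays the same over a general pencil. It is
a subgroup of $\Gamma$.
\end{say}

\begin{lem}\label{lem:independent}
The $2d$ elements $x_\nu-s_{i\nu}\in\Sigma_1$, for $1\le i\le d$ and $\nu=1,2$, are
linearly independent over $K'$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:B}\ref{it:inj} it is enough to prove that they are linearly
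independent over $K$ in $T[x_1,x_2]$. Write $x=(x_1,x_2)$ and
$s_i=(s_{i1},s_{i2})$, and suppose that $\sum_ia_i\cdot(x-s_i)=0$ with $a_i\in K^2$.
Then
\[
\textstyle\sum_ia_i=0\qquad\text{and}\qquad\sum_ia_i\cdot s_i=0 .
\]
Apply the transposition $(i\,j)\in\Gamma$ to the second relation and subtract. We
get $v\cdot(s_i-s_j)=0$ for $v=a_i-a_j$. Since $\Gamma=\mathfrak S_d$, it follows
that $\varphi_m(v\cdot x)=v\cdot s_m$ does not depend on $m$. So the element
$v\cdot x$ of $R$ lies in $\Frac A$. It is integral over $A$ and has degree $1$,
hence it lies in $A_1$. As $X$ is nondegenerate, this forces $v=0$. Thus all the
$a_i$ are equal, and they are zero since their sum is.
\end{proof}

\begin{thm}[= Theorem~\ref{thm:codim2}]\label{thm:codim2-body}
We have $L^q(P)_\ell=0$ whenever $q+\ell>d-2$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:main-body} only the case $q+\ell=d-1$ remains. Let $G$ be the
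augmented complex $E\to\Sigma$, and take $F$ and $\psi$ as in Notation~\ref{not:G}
for $J=P$. By (\ref{say:dual}) and Lemma~\ref{lem:factor}, we need to show that
$\psi^*\eta=0$ for every $i$ and every
\[
\eta\in\Ext^i_S(S/P,S)_u,\qquad\text{where } u=1-d-i .
\]
The nonzero terms of $G$ are $G_0,\dots,G_{d+1}$, and $\Ext^0_S(S/P,S)=0$. So we may
assume that $1\le i\le d+1$. Represent $\eta$ by a cocycle $F_i\to S$, and let
$\eta_\Sigma$ be its base change to $\Sigma$. Then $\psi^*\eta$ is represented by
\[
\zeta:=\eta_\Sigma\circ\psi_i:E_{i-1}=G_i\longrightarrow\Sigma .
\]
The module $G_i$ has a basis in degree $-u$, so $\zeta$ maps the basis elements into
$K'$. The module $G_{i-1}$ has a basis in degree $<-u$, so there are no nonzero
coboundaries in degree $u$. We claim that $\zeta=0$.

The complex $E^{(m)}$ has basis elements $e_{m1},e_{m2}\in E^{(m)}_0$ and
$w_m\in E^{(m)}_1$, with
\[
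\partial w_m=(x_1-s_{m1})\,e_{m2}-(x_2-s_{m2})\,e_{m1}.
\]
The products $b=b_1\otimes\dots\otimes b_d$, with $b_m\in\{e_{m1},e_{m2},w_m\}$,
form a basis of $E$. The homological degree of $b$ is the number of $m$ with
$b_m=w_m$.

Assume first that $i\le d$, and let $b$ be a basis element of $E_{i-1}$. Then
$b_m\ne w_m$ for some $m$. Let $b'$ be obtained from $b$ by replacing $b_m$ with
$w_m$. The cocycle condition $\zeta(\partial b')=0$ is a $K'$-linear relation among
the $2d$ elements of Lemma~\ref{lem:independent}, and one of its coefficients is
$\pm\zeta(b)$. Hence $\zeta(b)=0$.

Assume now that $i=d+1$. Then $E_d$ is generated by $w=w_1\otimes\dots\otimes w_d$.
By Lemma~\ref{lem:B}\ref{it:aut}, the transposition $(1\,2)\in\Gamma$ extends to a
graded automorphism $\tau$ of $\Sigma$ that fixes $S$ and $K'$. It exchanges
$s_{1\nu}$ with $s_{2\nu}$ and fixes the other $s_{m\nu}$. Exchanging the first two
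factors of $E$, with the usual sign rule, we obtain a $\tau$-semilinear chain
automorphism $\tau_G$ of $G$. It acts as $\tau$ on $G_0=\Sigma$, and
\[
\tau_G(w)=-w,
\]
because $w_1$ and $w_2$ have odd homological degree. Let $\tau_F=1\otimes\tau$ on
$F\otimes_S\Sigma$. Then $\tau_F^{-1}\circ\psi\circ\tau_G$ is $\Sigma$-linear and is
another lift of $G\to\Sigma/P\Sigma$, so it is homotopic to $\psi$. As there are no
nonzero coboundaries in degree $u$, and $\eta_\Sigma\circ\tau_F=\tau\circ\eta_\Sigma$,
we get
\[
\zeta=\eta_\Sigma\circ\tau_F^{-1}\circ\psi_i\circ\tau_G
=\tau^{-1}\circ\zeta\circ\tau_G .
\]
Evaluating at $w$ and using that $\tau$ fixes $K'$ gives $\zeta(w)=-\zeta(w)$. Thus
$\zeta=0$ in this case too.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eg}]
By Remark~\ref{rem:liftable} we have $L^q(P)=H^q_\frm(S/P)$ for all $q$. So
$H^q_\frm(S/P)_\ell=0$ for $q+\ell>d-2$, that is, $\reg P\le d-1$.
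\end{proof}

\begin{rem}
In this section the characteristic was used only in (\ref{say:galois}) and to divide
by $2$ and by $d$. Hence Theorem~\ref{thm:codim2} also holds in characteristic $p$
if $p\nmid2d$ and a general projection of $X$ has Galois group $\mathfrak S_d$.
Under these assumptions the Eisenbud--Goto inequality holds for $F$-pure domains of
codimension two.
\end{rem}

\begin{thebibliography}{ACGH85}

\bibitem[ACGH85]{ACGH85}
E.~Arbarello, M.~Cornalba, P.~A. Griffiths, and J.~Harris, \emph{Geometry of
algebraic curves. Vol.~I}, Grundlehren Math. Wiss., vol.~267, Springer, 1985.

\bibitem[Cav07]{Cav07}
G.~Caviglia, \emph{Bounds on the Castelnuovo--Mumford regularity of tensor
products}, Proc. Amer. Math. Soc. \textbf{135} (2007), 1949--1957.

\bibitem[Cha04]{Cha04}
M.~Chardin, \emph{Cohomology of projective schemes: from annihilators to vanishing},
J. Algebra \textbf{274} (2004), 68--79; arXiv:math/0209338.

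\bibitem[Cha07]{Cha07}
M.~Chardin, \emph{On the behavior of Castelnuovo--Mumford regularity with respect to
some functors}, arXiv:0706.2731.

\bibitem[CP99]{CP99}
M.~Chardin and P.~Philippon, \emph{R\'egularit\'e et interpolation}, J. Algebraic
Geom. \textbf{8} (1999), 471--481.

\bibitem[CH03]{CH03}
A.~Conca and J.~Herzog, \emph{Castelnuovo--Mumford regularity of products of
ideals}, Collect. Math. \textbf{54} (2003), 137--152.

\bibitem[DDM21]{DDM21}
H.~Dao, A.~De~Stefani, and L.~Ma, \emph{Cohomologically full rings}, Int. Math. Res.
Not. IMRN (2021), 13508--13545; arXiv:1806.00536.

\bibitem[DS02]{DS02}
H.~Derksen and J.~Sidman, \emph{A sharp bound for the Castelnuovo--Mumford
regularity of subspace arrangements}, Adv. Math. \textbf{172} (2002), 151--157.

\bibitem[DB81]{DB81}
Ph.~Du~Bois, \emph{Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere},
Bull. Soc. Math. France \textbf{109} (1981), 41--81.

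\bibitem[EG84]{EG84}
D.~Eisenbud and S.~Goto, \emph{Linear free resolutions and minimal multiplicity},
J. Algebra \textbf{88} (1984), 89--133.

\bibitem[GLP83]{GLP83}
L.~Gruson, R.~Lazarsfeld, and C.~Peskine, \emph{On a theorem of Castelnuovo, and the
equations defining space curves}, Invent. Math. \textbf{72} (1983), 491--506.

\bibitem[HK24]{HK24}
J.~I. Han and S.~Kwak, \emph{The surface counterexamples to the Eisenbud--Goto
conjecture}, Trans. Amer. Math. Soc. \textbf{377} (2024).

\bibitem[HH92]{HH92}
M.~Hochster and C.~Huneke, \emph{Infinite integral extensions and big
Cohen--Macaulay algebras}, Ann. of Math. (2) \textbf{135} (1992), 53--89.

\bibitem[Kol99]{Kol99}
J.~Koll\'ar, \emph{Effective Nullstellensatz for arbitrary ideals}, J. Eur. Math.
Soc. \textbf{1} (1999), 313--337.

\bibitem[KK20]{KK20}
J.~Koll\'ar and S.~J. Kov\'acs, \emph{Deformations of log canonical and $F$-pure
singularities}, Algebr. Geom. \textbf{7} (2020), 758--780.

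\bibitem[MSS17]{MSS17}
L.~Ma, K.~Schwede, and K.~Shimomoto, \emph{Local cohomology of Du Bois singularities
and applications to deformations in families}, Compos. Math. \textbf{153} (2017),
2147--2170.

\bibitem[Mac16]{Mac16}
F.~S. Macaulay, \emph{The algebraic theory of modular systems}, Cambridge University
Press, 1916.

\bibitem[MP18]{MP18}
J.~McCullough and I.~Peeva, \emph{Counterexamples to the Eisenbud--Goto regularity
conjecture}, J. Amer. Math. Soc. \textbf{31} (2018), 473--496.

\bibitem[Sch04]{Sch04}
H.~Schoutens, \emph{Canonical big Cohen--Macaulay algebras and rational
singularities}, Illinois J. Math. \textbf{48} (2004), 131--150.

\bibitem[Sid02]{Sid02}
J.~Sidman, \emph{On the Castelnuovo--Mumford regularity of products of ideal
sheaves}, Adv. Geom. \textbf{2} (2002), 219--229.

\bibitem[Vas96]{Vas96}
W.~V. Vasconcelos, \emph{The reduction number of an algebra}, Compositio Math.
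\textbf{104} (1996), 189--197.

\end{thebibliography}

\end{document}
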